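\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\En}{\mathcal E}
\newcommand{\Sl}{\mathcal S}
\newcommand{\I}{\mathcal I}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}

\title[The exponential wall for Coulombic wave functions]{The Exponential Wall for Coulombic Many-Electron Wave Functions}
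\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that expansions in Slater determinants suffer from the curse of dimensionality for every large molecule. Consider neutral molecules with $N$ electrons, bounded nuclear charges, and bond lengths bounded above and below. Let $E$ be the ground state energy and $E_\HF$ the Hartree--Fock energy. For each $\varepsilon>0$ there is $c>0$ such that, for large $N$,
\[ \ip{\Psi,H\Psi}-E\geq|\ip{\Phi,\Psi}|^2\,(E_\HF-E)-\varepsilon N \]
for all normalized $\Psi$ and $\Phi$, provided $\Phi$ is a linear combination of at most $e^{cN}$ determinants with arbitrary orbitals. We also prove that $E_\HF-E\geq c_0N$. Exponentially many determinants are therefore needed to recover any fixed fraction of the correlation energy, or to reach any fixed overlap with a ground state.

For systems of well separated helium atoms, an exponential lower bound survives multiplication by any Jastrow factor of finite range. This includes the cut-off factors that raise the spectral Barron regularity to every order below two. The constants in the associated dimension-independent approximation rates must grow exponentially with $N$.
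\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Let $L$ nuclei with charges $Z_1,\ldots,Z_L$ be fixed at $R_1,\ldots,R_L\in\R^3$. The Hamiltonian of $N$ electrons,
\begin{equation}\label{eq:H}
H=-\sum_{i=1}^N\Delta_{x_i}-\sum_{i=1}^N\sum_{\nu=1}^L\frac{Z_\nu}{|x_i-R_\nu|}+\sum_{1\leq i<j\leq N}\frac1{|x_i-x_j|},
\end{equation}
acts on the antisymmetric space $\bigwedge^N\h$, where $\h=L^2(\R^3;\C^2)$. For a unit vector $\Psi$ we write $\En(\Psi)=\ip{\Psi,H\Psi}$, with the value $+\infty$ outside $H^1$. The ground state energy $E$ is the infimum of $\En$. The Hartree--Fock energy $E_\HF$ is its infimum over single Slater determinants, and $E_\HF-E$ is the correlation energy.

Much of the regularity theory for \eqref{eq:H} is motivated by the hope of approximating eigenfunctions at a cost that is not exponential in $N$. Mixed Sobolev regularity gives sparse determinant expansions whose convergence exponent is independent of $N$ \cite{Yserentant2010,GriebelHamaekers2026}. Spectral Barron regularity does the same for shallow networks, through the sampling argument of \cite{Barron1993}. Yserentant \cite{Yserentant2026} showed that bound states lie in the Barron space $\mathcal B^s$ for $s<1$. Ehrlacher \cite{Ehrlacher2026} and Ming and Yu \cite{MingYu2026a} reached every $s<2$ after division by a cut-off Jastrow factor. Ming and Yu also proved that this range is optimal among universal factors, and they determined the sharp mixed Barron regularity \cite{MingYu2026b}. The constants in the resulting error bounds depend on $N$. Whether the curse of dimensionality has been overcome depends on how fast they grow.

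In physics the expectation is pessimistic. Kohn \cite{Kohn1999}, following Van Vleck \cite{VanVleck1936}, argued that wave function expansions meet an \emph{exponential wall}, and that approximate wave functions of large systems are nearly orthogonal to the exact one. The same issue governs the choice of initial states in quantum algorithms \cite{LeeEtAl2023}. The usual arguments count parameters or consider noninteracting copies of a small system. This paper proves the wall for interacting molecules of arbitrary shape, with orbitals that may be optimized separately in every determinant.

\subsection{Molecules, determinants, and Jastrow factors}

Fix $Z\geq1$ and $0<d\leq d'$. By a \emph{molecule} we mean a system \eqref{eq:H} such that
\begin{enumerate}[label=(\alph*)]
\item the $Z_\nu$ are integers in $[1,Z]$, and $N=\sum_\nu Z_\nu$;
\item distinct nuclei are at distance at least $d$;
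\item the graph joining nuclei at distance at most $d'$ is connected.
\end{enumerate}
Chains, sheets, crystals, and disordered solids are all allowed. We make no assumption about a spectral gap or the uniqueness of the ground state.

Let $\Sl_n$ be the set of all vectors
\[ \Phi=\sum_{k=1}^n f_{k,1}\wedge\cdots\wedge f_{k,N},\qquad f_{k,i}\in\h. \]
The orbitals need not be orthogonal or smooth, they may mix the spin components, and their norms are unrestricted.

A \emph{Jastrow factor of range $r$} is a function $e^F$, where $F=\sum_{I\subset\{1,\ldots,N\}}F_I$ is symmetric in the electrons, each $F_I$ is a bounded function of the positions and spins of the electrons in $I$, and $F_I=0$ whenever two of these electrons are more than $r$ apart. The factors $e^{F_{2,\mathrm{cut}}}$ and $e^{F_{2,\mathrm{cut}}+F_{3,\mathrm{cut}}}$ of Fournais et al.~\cite{FournaisEtAl2005}, which are the ones used in \cite{MingYu2026a}, have range $4$.

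\subsection{Main results}

In parts (i)--(iii) of the following theorem, the constants may depend on $Z,d,d'$, but not on the molecule.

\begin{theorem}[Main results]\label{thm:main}\leavevmode
\begin{enumerate}
\item For every $\varepsilon>0$ there are $c>0$ and $N_0$ with the following property. For every molecule with $N\geq N_0$, every $n\leq e^{cN}$, and all unit vectors $\Phi\in\Sl_n$ and $\Psi\in\bigwedge^N\h$,
\begin{equation}\label{eq:main}
\En(\Psi)-E\geq|\ip{\Phi,\Psi}|^2\,(E_\HF-E)-\varepsilon N.
\end{equation}
In particular, $\En(\Phi)\geq E_\HF-\varepsilon N$.
\item There are $c_0>0$ and $N_0$ such that every molecule with $N\geq N_0$ satisfies
\[ E_\HF-E\geq c_0N. \]
\item For every $\vartheta>0$ there are $c>0$ and $N_0$ such that, for every molecule with $N\geq N_0$, every $n\leq e^{cN}$, every unit vector $\Phi\in\Sl_n$, and every normalized ground state $\Psi_0$,
\[ E_\HF-\En(\Phi)\leq\vartheta\,(E_\HF-E),\qquad |\ip{\Phi,\Psi_0}|^2\leq\vartheta. \]
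\item For every $r>0$ there are $d_r,c>0$ and $N_0$ with the following property. Suppose that $Z_\nu=2$ for all $\nu$, that $N=2L\geq N_0$, and that distinct nuclei are at distance at least $d_r$. If $\Psi$ is a unit vector with $\En(\Psi)\leq E+cN$, then
\[ \|\Psi-e^F\Phi\|\geq\tfrac12 \]
for every Jastrow factor of range $r$ and every $\Phi\in\Sl_n$ with $n\leq e^{cN}$.
\end{enumerate}
\end{theorem}

Part (i) says that subexponentially many determinants give the same energy per electron as a single one. This applies to truncated and selected configuration interaction, to multiconfiguration methods, and to nonorthogonal expansions. Part (ii) says that the correlation energy is extensive. A condition such as (c) is needed here, since $E_\HF-E$ tends to zero when hydrogen atoms are pulled apart. Part (iii), the exponential wall, follows by applying (i) with $\varepsilon=\vartheta c_0$ to $\Psi=\Phi$ and to $\Psi=\Psi_0$.

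Parts (iii) and (iv) bound the constants in the approximation results quoted above. Antisymmetrization is an orthogonal projection that commutes with $e^F$ and turns a product of one-electron functions into a determinant. Hence the $L^2$ lower bounds hold for every sum of $n$ such products. This covers sparse grids and canonical tensor formats. It also covers the approximants supplied by a Fourier $L^1$ bound, namely cosine networks with a product envelope, in which each neuron contributes two products. Any estimate $\|\Psi_0-\Psi_n\|\leq C_Nn^{-\alpha}$ for these approximants, with $\alpha>0$ fixed, therefore has exponentially large $C_N$. This is true for every molecule without a Jastrow factor, and for the systems in (iv) with one.

We know of no earlier lower bound of this kind for interacting molecules. Friesecke \cite{Friesecke2003} proved that Coulombic eigenfunctions are not finite sums of determinants, a statement at fixed $N$. The failure of size consistency in truncated configuration interaction is a textbook computation for noninteracting copies \cite{SzaboOstlund}. Zweig and Bruna \cite{ZweigBruna2022} obtained an exponential lower bound on the number of determinants for a specially constructed antisymmetric function. The QMA-hardness theorem in \cite{OpenAI2026} concerns specially designed nuclear configurations and a much finer accuracy. Bach \cite{Bach1992} and Graf and Solovej \cite{GrafSolovej1994} bounded the correlation energy from above, and our ball-by-ball comparison with the Hartree--Fock functional follows their approach.

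Several other ingredients have precedents. Bounding a rank by flattening is the partial derivative method \cite{NisanWigderson1997}. Two-copy tests for fermionic Gaussian states appear in \cite{Bravyi2005,LyuBu2024}, and the relation between purity after particle loss and two-copy interference is familiar for bosons \cite{LupuGladsteinEtAl2024}. Conditioning on a few measurements to reduce correlations is the correlation rounding of \cite{RaghavendraTan2012,BrandaoHarrow2016}. We combine these ideas to show that a state which overlaps a short determinant expansion obeys Wick's rule locally after conditioning.

That statement is proved in \S~\ref{sec:twocopy}, and \S~\ref{sec:apriori} collects Coulomb estimates that are uniform in $N$. Parts (i), (ii), and (iv) of Theorem~\ref{thm:main} are proved in \S~\ref{sec:collapse}, \S~\ref{sec:extensive}, and \S~\ref{sec:jastrow}, respectively.

\section{The two-copy inequality}\label{sec:twocopy}

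This section does not involve the Hamiltonian. We first show that overlap with $\Sl_n$ forces two copies of a state to overlap their image under a rotation. We then show that violations of Wick's rule make this second overlap exponentially small.

\subsection{Rank and interference}

Let $\mathfrak H$ be a separable Hilbert space with fermionic Fock space $\mathcal F(\mathfrak H)$, and define $\Sl_n$ with orbitals in $\mathfrak H$. We write $\Gamma$ and $\dG$ for second quantization. Scalar products are linear in the second argument. We identify $\mathcal F(\mathfrak H\oplus\mathfrak H)$ with $\mathcal F(\mathfrak H)\otimes\mathcal F(\mathfrak H)$ by the exterior product. Operators that are even in each copy then act as ordinary tensor products. Put
\[ \mathsf J(f,f')=(-f',f),\qquad \mathcal U=\Gamma\bigl(2^{-1/2}(1+\mathsf J)\bigr). \]
The operator $\mathcal U$ is unitary, and $\mathcal U^2=\Gamma(\mathsf J)$.

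\begin{lemma}[Two-copy inequality]\label{lem:twocopy}
Let $\Phi\in\Sl_n$ be a unit vector with $N$ particles. If $\xi\in\mathcal F(\mathfrak H)$ has bounded particle number and the same parity as $\Phi$, then
\[ |\ip{\Phi,\xi}|^4\leq n\,\ip{\xi\otimes\xi,\ \mathcal U(\xi\otimes\xi)}. \]
\end{lemma}

\begin{proof}
Let $Bf=2^{-1/4}(f,f)$. Fix an orthonormal basis of $\mathfrak H$, let $e_I$ be the corresponding wedge products, and define a matrix $\mathsf M(\xi)$ by
\[ \Gamma(B)\xi=\sum_{I,K}\mathsf M_{IK}(\xi)\,e_I\otimes e_K. \]
Since $B^*B=2^{1/2}$, we have $\Tr\mathsf M(\Phi)^*\mathsf M(\xi)=2^{N/2}\ip{\Phi,\xi}$ and $\|\mathsf M(\Phi)\|_\HS=2^{N/4}$. The image of a determinant is a sum of $2^N$ elementary tensors, so $\mathsf M(\Phi)$ has rank at most $n2^N$. H\"older's inequality for Schatten norms gives
\[ 2^{N/2}|\ip{\Phi,\xi}|\leq\|\mathsf M(\Phi)\|_{4/3}\|\mathsf M(\xi)\|_4\leq(n2^N)^{1/4}\,2^{N/4}\,\|\mathsf M(\xi)\|_4. \]

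It remains to compute $\|\mathsf M(\xi)\|_4^4$. On four copies of $\mathfrak H$, let $\Sigma(f_1,f_2,f_3,f_4)=(f_1,-f_4,f_3,f_2)$. Then
\[ \Gamma(\Sigma)\,e_I\otimes e_K\otimes e_{I'}\otimes e_{K'}
=(-1)^{|K'|+|K||K'|+(|K|+|K'|)|I'|}\,e_I\otimes e_{K'}\otimes e_{I'}\otimes e_K. \]
Consider the expectation of $\Gamma(\Sigma)$ in $\Gamma(B)\xi\otimes\Gamma(B)\xi$. Because $\xi$ has definite parity, only terms with $|K|\equiv|K'|\pmod 2$ contribute, and for them the sign is $+1$. The expectation thus equals $\|\mathsf M(\xi)\|_4^4$. It also equals $\ip{\xi\otimes\xi,\mathcal U(\xi\otimes\xi)}$, since $(B\oplus B)^*\Sigma(B\oplus B)=2^{-1/2}(1+\mathsf J)$.
\end{proof}

\subsection{Local measurements and Wick's rule}

Let $\h_1,\ldots,\h_m\subset\mathfrak H$ be mutually orthogonal subspaces of dimension $D$, each with an orthonormal basis. We call them blocks. In this subsection $C\geq1$ depends only on $D$. Let $\mathcal A_b$ be the algebra of even polynomials in the creation and annihilation operators of $\h_b$. These algebras commute with each other.

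In every $\mathcal A_b$ fix the same finite family of positive operators $M_y$, $y\in Y$, which sum to one and span $\mathcal A_b$. For instance, take suitable multiples of $1\pm O$, with $O$ running through a Hermitian basis of norm one. For $\I\subset\{1,\ldots,m\}$ and $\omega\in Y^\I$, let $M_\omega$ be the product of the corresponding operators. A unit vector $\Psi$ with $N$ particles defines consistent probabilities and conditional states
\[ \mathbb P(\omega)=\ip{\Psi,M_\omega\Psi},\qquad \Psi_\omega=\mathbb P(\omega)^{-1/2}M_\omega^{1/2}\Psi. \]
For $b\notin\I$, let $\kappa_b(\omega)\leq4$ be the largest modulus of the cumulants
\begin{equation}\label{eq:cumulant}
\kappa_{ijkl}=\ip{a_i^*a_j^*a_ka_l}-\ip{a_i^*a_l}\ip{a_j^*a_k}+\ip{a_i^*a_k}\ip{a_j^*a_l}-\ip{a_i^*a_j^*}\ip{a_ka_l},
\end{equation}
where the indices run over the basis of $\h_b$ and the expectations are taken in $\Psi_\omega$.

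\begin{lemma}[Suppression of non-Gaussian outcomes]\label{lem:suppress}
Let $\Phi\in\Sl_n$ be a unit vector with $N$ particles, let $\I,\I'$ be disjoint, and let $\omega\in Y^\I$ have positive probability. Let $p$ be the conditional law of the outcome on $\I'$ given $\omega$, and let $q$ be the product of the one-block marginals of $p$. Suppose that $p\leq e^\alpha q$ on $\mathcal Y\subset Y^{\I'}$. Then $\xi=\sum_{y\in\mathcal Y}M_\omega M_y\Psi$ satisfies
\[ |\ip{\Phi,\xi}|^4\leq n\exp\Bigl(2\alpha+Cs^2|\I'|-4s\sum_{b\in\I'}\kappa_b(\omega)\Bigr),\qquad 0<s\leq1. \]
\end{lemma}

\begin{proof}
For $b\in\I'$ choose indices and a phase $\zeta$ with $\zeta\kappa_{ijkl}=-\kappa_b(\omega)$. Let $W_b$ be the sum of $\zeta a_i^*a_j^*a_ka_l$ and its adjoint, and put
\[ W_b^{(2)}=W_b\otimes1+1\otimes W_b,\qquad X_b=W_b^{(2)}-\mathcal U^*W_b^{(2)}\mathcal U,\qquad X=\sum_{b\in\I'}X_b. \]
Since $\mathcal U^2$ commutes with $W_b^{(2)}$, we have $\mathcal U^*X\mathcal U=-X$, and hence $\mathcal U=e^{sX}\mathcal Ue^{sX}$. Lemma~\ref{lem:twocopy} gives
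\begin{equation}\label{eq:tilt}
|\ip{\Phi,\xi}|^4\leq n\,\|e^{sX}(\xi\otimes\xi)\|^2.
\end{equation}

The operator $\mathcal U^*W_b^{(2)}\mathcal U$ is the sum, over both signs, of $W_b$ with $a$ replaced by $(a\pm a')/\sqrt2$, where $a'$ belongs to the second copy. Terms that are odd in $a'$ cancel, so $X_b\in\mathcal A_b\otimes\mathcal A_b$. In the state $\Psi_\omega\otimes\Psi_\omega$, the remaining terms give $\ip{W_b}$ plus the three Wick pairings of $W_b$. Therefore $X_b$ has expectation $-2\kappa_b(\omega)$ in this state.

Write $X_b=\sum_{y,y'\in Y}\widehat X_b(y,y')M_y\otimes M_{y'}$ with real coefficients bounded by $C$, and put $\widehat X=\sum_b\widehat X_b$. Let $\mathsf V$ be the isometry $\phi\mapsto(M_{\omega'}^{1/2}M_y^{1/2}\phi)_{\omega',y}$, indexed by all outcomes on $\I\cup\I'$. Then $\xi=\mathsf V^*\one_{\{\omega\}\times\mathcal Y}\mathsf V\Psi$. Regarding $\widehat X$ as a multiplication operator, we have
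\[ \bigl\|e^{sX}(\mathsf V\otimes\mathsf V)^*e^{-s\widehat X}\bigr\|^2
=\Bigl\|\prod_{b\in\I'}e^{sX_b}\Bigl(\sum_{y,y'}e^{-2s\widehat X_b(y,y')}M_y\otimes M_{y'}\Bigr)e^{sX_b}\Bigr\|\leq e^{Cs^2|\I'|}, \]
because the first-order terms cancel in each factor. It follows that
\[ \|e^{sX}(\xi\otimes\xi)\|^2\leq e^{Cs^2|\I'|}\sum_{y,y'\in\mathcal Y}p(y)p(y')e^{2s\widehat X(y,y')}
\leq e^{2\alpha+Cs^2|\I'|}\prod_{b\in\I'}\mathbb E_{q\times q}\,e^{2s\widehat X_b}. \]
Under $q\times q$ the variable $\widehat X_b$ has mean $-2\kappa_b(\omega)$. Each factor is thus at most $e^{-4s\kappa_b(\omega)+Cs^2}$, and \eqref{eq:tilt} completes the proof.
\end{proof}

\begin{proposition}[Conditional Wick rule]\label{prop:wick}
For every $D$ and $0<\eta<1$ there is $c>0$ with the following property. Suppose that $cm\geq\max\{1,\log n\}$, and let $\Psi$ and $\Phi\in\Sl_n$ be unit vectors with $N$ particles. Then there is a set $\I$ with $|\I|\leq\eta m$ such that the event
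\[ G=\Bigl\{\omega\in Y^\I:\ \sum_{b\notin\I}\kappa_b(\omega)\leq\eta m\Bigr\} \]
has probability $\mathbb P(G)\geq|\ip{\Phi,\Psi}|^2-\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1. A range of almost constant entropy.}
Let $J\geq2/\eta$ be a large integer, depending only on $D$ and $\eta$, and put $c=J^{-J}/2$. Then $k_0=\lfloor mJ^{-J}\rfloor\geq\max\{1,\log n\}$.

Order the blocks uniformly at random. For $k<m$, let $h_k$ be the Shannon entropy of the outcome in block $k+1$ given the first $k$ outcomes, averaged over the ordering. Put $h_m=0$. The sequence $h_k$ is nonincreasing and lies in $[0,\log|Y|]$. Hence there is $k=k_0J^j$ with $0\leq j<J$ such that $h_k-h_{Jk}\leq C/J$.

Let $\I$ consist of the first $k$ blocks and $\I'$ of the next $m'=(J-1)k$. Then $k\leq\eta m$, $m'\geq J-1$, and $\log n\leq k\leq2m'/J$. With $p$ and $q$ as in Lemma~\ref{lem:suppress}, the chain rule gives
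\begin{equation}\label{eq:plateau}
\mathbb E\log\frac pq=\sum_{i=k}^{Jk-1}(h_k-h_i)\leq\frac{Cm'}J,
\end{equation}
where the expectation is over the ordering and the outcomes.

\emph{Step 2. Two rare events.}
Let $B_1$ be the event $\log(p/q)>m'J^{-1/2}$. The negative part of $\log(p/q)$ has mean at most one, so \eqref{eq:plateau} gives $\mathbb P(B_1)\leq CJ^{-1/2}$.

Let $B_2$ be the event that $\omega\notin G$ and $\sum_{b\in\I'}\kappa_b(\omega)\leq\eta m'/2$. Given $\I$ and $\omega$, the set $\I'$ is a uniform sample from the remaining blocks. Chebyshev's inequality gives $\mathbb P(B_2)\leq C/(\eta^2m')$. For large $J$ we can therefore fix an ordering for which $\mathbb P(B_1\cup B_2)\leq\eta/2$.

\emph{Step 3. The remaining outcomes.}
Let $M$ be the sum of $M_\omega M_y$ over the event $G\cup B_1\cup B_2$. Since $0\leq M\leq1$,
\[ |\ip{\Phi,M\Psi}|^2\leq\ip{\Psi,M\Psi}\leq\min\{1,\mathbb P(G)+\eta/2\}. \]
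The vector $(1-M)\Psi$ is a sum of at most $|Y|^k$ vectors of the form in Lemma~\ref{lem:suppress}. For each of them $\alpha=m'J^{-1/2}$ and $\sum_{b\in\I'}\kappa_b>\eta m'/2$. Taking $s$ to be a small multiple of $\eta$, we obtain
\[ |\ip{\Phi,(1-M)\Psi}|\leq\exp\bigl(m'(CJ^{-1/2}-\eta^2/C)\bigr)\leq\eta/8 \]
for large $J$. The last two estimates imply the assertion.
\end{proof}

\section{Uniform estimates for the Coulomb energy}\label{sec:apriori}

From here to the end of \S~\ref{sec:extensive}, $C$ depends only on $Z,d,d'$ unless stated otherwise. We use two decompositions of the Coulomb kernel. The first controls the long-range field, and the second measures the error of the Hartree--Fock functional.

Fix a smooth radial probability density $g$ supported in $B(0,1/2)$, and put
\[ v=g*g*|\cdot|^{-1},\qquad u=|\cdot|^{-1}-v. \]
By Newton's theorem, $0\leq u\leq|\cdot|^{-1}$, and $u$ vanishes outside the unit ball. Write $\|q\|_v^2=\iint v(x-y)\dd q(x)\dd q(y)$. Fourier transformation gives
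\begin{equation}\label{eq:dual}
\Bigl|\int(g*f)\dd q\Bigr|\leq C\|\nabla f\|_2\|q\|_v.
\end{equation}
Let $\mu=\sum_\nu Z_\nu\delta_{R_\nu}$, $U=\frac12\|\mu\|_v^2$, and $\sigma=\sum_i\delta_{x_i}-\mu$. For any number $N'$ of electrons,
\begin{equation}\label{eq:split}
H+U=\sum_i\bigl(-\Delta_{x_i}-u*\mu(x_i)\bigr)+\sum_{i<j}u(x_i-x_j)+\tfrac12\|\sigma\|_v^2-\tfrac12v(0)N'.
\end{equation}
The nuclei are separated, so Hardy's inequality yields $u*\mu\leq-\frac12\Delta+C$. In particular, $H+U\geq-CN'$.

The second decomposition is that of Fefferman and de la Llave \cite{FeffermanLlave1986}. On balls $B=B(z,r)$, let $\dd\lambda=\pi^{-1}r^{-5}\dd r\dd z$. Then
\[ \frac1{|x-y|}=\int\one_B(x)\one_B(y)\dd\lambda(B). \]
For a one-particle density matrix $0\leq\gamma\leq1$ with density $\rho$, put $T(\gamma)=\Tr(-\Delta)\gamma$ and $n_B=\int_B\rho$. Define
\begin{align*}
\mathcal G(\gamma)&=\Tr\bigl(-\Delta-|\cdot|^{-1}*\mu\bigr)\gamma+\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\dd x\dd y+U,\\
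\En^\HF(\gamma)&=\mathcal G(\gamma)-U-\frac12\int\|\one_B\gamma\one_B\|_\HS^2\dd\lambda.
\end{align*}
The functional $\mathcal G$ is convex, and $\En^\HF$ is the Hartree--Fock functional. Lieb's variational principle \cite{Lieb1981} states that
\begin{equation}\label{eq:Lieb}
\En^\HF(\gamma)\geq E_\HF\qquad\text{if }0\leq\gamma\leq1\text{ and }\Tr\gamma\leq N.
\end{equation}
It is stated there for $\Tr\gamma=N$, and smaller traces are handled by adding density at infinity. For the same reason, $H\geq E$ on every sector with at most $N$ electrons.

Now let $\varrho$ be a state on $\mathcal F(\h)$ with one-particle density matrix $\gamma$. For an orthogonal projection $P$ on $\h$, put $N_P=\dG(P)$ and
\[ \Theta_\varrho(P)=\ip{N_P(N_P-1)}_\varrho-(\Tr P\gamma)^2+\|P\gamma P\|_\HS^2. \]
The energy of $\varrho$ then satisfies
\begin{equation}\label{eq:Theta}
\En(\varrho)=\En^\HF(\gamma)+\frac12\int\Theta_\varrho(\one_B)\dd\lambda,\qquad
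\Theta_\varrho(\one_B)\geq\|\one_B\gamma\one_B\|_\HS^2-\min\{n_B,n_B^2\}.
\end{equation}
The inequality holds because $N_P(N_P-1)$ and the variance of $N_P$ are nonnegative. The Lieb--Thirring inequality $\int\rho^{5/3}\leq CT(\gamma)$ \cite{LiebSeiringer2010} and H\"older's inequality give
\begin{equation}\label{eq:tails}
\int_{r\leq r_1}n_B^{5/3}\dd\lambda\leq Cr_1T(\gamma),\qquad\int_{r\geq r_1}n_B\dd\lambda\leq\frac{C\Tr\gamma}{r_1}
\end{equation}
for every $r_1>0$. Note that $\min\{n_B,n_B^2\}\leq n_B^{5/3}$.

\begin{lemma}[Locally neutral charges]\label{lem:neutral}
Let $q=\sum_zq_z$, where the $q_z$ are Hilbert space valued $L^2$ functions with zero integral, supported in balls of radius $\Lambda$. Suppose that no point lies in more than $K$ of these balls. Then
\[ \iint\frac{\ip{q(x),q(y)}}{|x-y|}\dd x\dd y\leq C_{\Lambda,K}\sum_z\|q_z\|_2^2. \]
\end{lemma}

\begin{proof}
It suffices to treat one scalar component. Poincar\'e's inequality on each ball gives $|\int qf|^2\leq C_{\Lambda,K}\|\nabla f\|_2^2\sum_z\|q_z\|_2^2$. The left-hand side of the assertion is $4\pi\|q\|_{\dot H^{-1}}^2$.
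\end{proof}

\begin{lemma}[A priori bounds]\label{lem:apriori}
The following statements hold for every molecule.
\begin{enumerate}
\item There is $0\leq\gamma_*\leq\frac12$ of rank at most $2N$ and trace $N-N^{3/5}$, supported within distance one of the nuclei, with $T(\gamma_*)+\mathcal G(\gamma_*)\leq CN$. Consequently,
\[ -CN\leq E+U\leq E_\HF+U\leq CN. \]
\item Let $\Psi$ be a unit vector with $\En(\Psi)\leq E_\HF+N$, one-particle density matrix $\gamma$, and density $\rho$. Then
\[ T(\gamma)+\Bigl\langle\sum_{i<j}u(x_i-x_j)+\|\sigma\|_v^2\Bigr\rangle_\Psi\leq CN,\qquad\mathcal G(\gamma)\leq CN. \]
\item Let $R\geq3$, and let $N$ be large in terms of $R$. For $1\leq r\leq R$, an $r$-separated set of nuclei has at most $CN/r$ elements. In the situation of \textup{(ii)}, the mass of $\rho$ at distance more than $R$ from all nuclei is at most $CN/\sqrt{\log R}$.
\end{enumerate}
\end{lemma}

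\begin{proof}
Around $R_\nu$ place $2Z_\nu$ orthonormal smooth orbitals, taken from a fixed list and supported in a ball of radius $\min\{1,d\}/2$. Give each of them occupation $1/2$. The resulting density $\rho_1$ satisfies $\|\rho_1-\mu\|_v^2\leq CN$ by Lemma~\ref{lem:neutral}. Let $\gamma_*$ be this operator multiplied by $1-N^{-2/5}$. Separation of the nuclei gives $\|\mu\|_v^2\leq CN^{5/3}$, so the density $\rho_*$ of $\gamma_*$ also satisfies $\|\rho_*-\mu\|_v^2\leq CN$. Hence
\[ \mathcal G(\gamma_*)=\Tr(-\Delta-u*\mu)\gamma_*+\frac12\int(u*\rho_*)\rho_*+\frac12\|\rho_*-\mu\|_v^2\leq CN. \]
With \eqref{eq:Lieb} and \eqref{eq:split}, this proves (i) and the first bound in (ii). The second bound in (ii) follows from \eqref{eq:Theta} and \eqref{eq:tails} with $r_1=1$.

For large $N$, no ball of radius $R$ contains all nuclei. By connectedness, each open ball $B(R_\nu,r/2)$ then contains at least $r/(2d')$ nuclei. This proves the first claim in (iii). Let $\delta(x)$ be the distance from $x$ to the nuclei. Covering by balls around a maximal $r$-separated set shows that $|\{\delta\leq r\}|\leq CNr^2$ for $1\leq r\leq R$. Put
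\[ f=\min\Bigl\{1,\frac{\log_+((R-1)/\delta)}{\log(R-1)}\Bigr\}. \]
Summation over dyadic shells gives $\|\nabla f\|_2^2\leq CN/\log R$. The function $g*f$ takes values in $[0,1]$, equals one at the nuclei, and vanishes where $\delta\geq R$. By neutrality, \eqref{eq:dual}, and (ii),
\[ \int_{\delta>R}\rho\leq\int(g*f)\dd(\mu-\rho)\leq\frac{CN}{\sqrt{\log R}}.\qedhere \]
\end{proof}

\section{Collapse to the Hartree--Fock energy}\label{sec:collapse}

We now apply Proposition~\ref{prop:wick} to a molecule. Measuring the electrons themselves could destroy local neutrality and cost more than $O(N)$ in energy. We therefore split off a small fraction of the electrons, measure only those, and restore the lost charge from the reference state $\gamma_*$.

The following operation will be used twice. Let $\varrho$ be an even state with density matrix $\gamma$, and let a second copy of the Fock space carry the gauge-invariant quasi-free state with density matrix $\gamma_0$. Restrict the product state to the modes $\sqrt{1-t}\,a+\sqrt t\,a'$. By Wick's rule for the second copy, the resulting state $\varrho'$ satisfies
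\begin{equation}\label{eq:mix}
\gamma'=(1-t)\gamma+t\gamma_0,\qquad\Theta_{\varrho'}(P)=(1-t)^2\Theta_\varrho(P).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We may assume that $\En(\Psi)\leq E_\HF$, since otherwise \eqref{eq:main} is trivial. Let $\gamma$ be the density matrix of $\Psi$. The parameters $t,r_0,h,\eta\in(0,1/2)$ and $A,\ell,R\geq3$, with $\ell/h$ an integer, will be chosen independently of the molecule.

\emph{Step 1. The conditional states.}
Put $\bar\gamma=\theta\gamma+(1-\theta)\gamma_*$, where $\theta=(1-t)^2$. Tile $\R^3$ by cubes of side $\ell$. By averaging over translations, we can arrange that the density of $\bar\gamma$ has mass at most $CN/(r_0\ell)$ within distance $2/r_0$ of the faces.

Let $Q_1,\ldots,Q_m$ be the cubes that come within distance $R$ of a nucleus. Then $N/C_{\ell}\leq m\leq C_{\ell,R}N$. Divide each $Q_b$ into cells of side $h$, and let $\h_b$ be spanned by the normalized indicators of these cells with either spin. Thus $D=2(\ell/h)^3$.

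Let $\iota f=(\sqrt{1-t}\,f,\sqrt t\,f)$. This is an isometry from $\h$ to $\h\oplus\h$, so $\Gamma(\iota)$ preserves overlaps and the class $\Sl_n$. Apply Proposition~\ref{prop:wick} to $\Gamma(\iota)\Psi$ and $\Gamma(\iota)\Phi$, with the blocks $0\oplus\h_b$. This is possible if $N$ is large and $\log n\leq cN$ with $c$ small. We obtain $\I$ and $G$.

For each outcome $\omega$, restrict the conditional state to the first copy of $\h$. Then apply \eqref{eq:mix} with $\gamma_0=(2-t)\gamma_*$. Call the resulting state $\varrho_\omega$ and its density matrix $\gamma_\omega$. It contains at most $3N$ electrons.

Let $b\notin\I$, and let $P$ project onto a set of basis vectors of $\h_b$. By \eqref{eq:cumulant}, the value of $\Theta(P)$ for the conditional state in the second copy is
\[ \sum_{i,j}\bigl(\kappa_{ijji}+|\ip{a'_ja'_i}|^2\bigr)\geq-D^2\kappa_b(\omega). \]
For $f\in\h_b$, the operator $\sqrt t\,a(f)-\sqrt{1-t}\,a'(f)$ annihilates $\Gamma(\iota)\Psi$ and commutes with $M_\omega$. The value in the first copy is therefore $(1-t)^2/t^2$ times the value in the second. Together with \eqref{eq:mix}, this gives
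\begin{equation}\label{eq:block}
\Theta_{\varrho_\omega}(P)\geq-t^{-2}D^2\kappa_b(\omega)\qquad(b\notin\I).
\end{equation}
For $b\in\I$ we use the trivial bound $\Theta_{\varrho_\omega}(P)\geq-D^2$.

\emph{Step 2. The averaged state.}
The average $\bar\varrho=\mathbb E\varrho_\omega$ does not depend on the measurement. It is obtained from $\Psi$ by applying \eqref{eq:mix} first with $\gamma_0=0$ and then with $\gamma_0=(2-t)\gamma_*$. Hence its density matrix is $\bar\gamma$, and $\Theta_{\bar\varrho}=\theta^2\Theta_\Psi$. Positivity of $\gamma$ and $\gamma_*$ gives $\|\one_B\bar\gamma\one_B\|_\HS\geq\theta\|\one_B\gamma\one_B\|_\HS$. By \eqref{eq:Theta}, convexity of $\mathcal G$, and Lemma~\ref{lem:apriori},
\begin{equation}\label{eq:average}
\begin{aligned}
\En(\bar\varrho)+U&\leq\theta^2(\En(\Psi)+U)+(\theta-\theta^2)\mathcal G(\gamma)+(1-\theta)\mathcal G(\gamma_*)\\
&\leq\En(\Psi)+U+CtN.
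\end{aligned}
\end{equation}
Also $\mathbb E\,T(\gamma_\omega)=T(\bar\gamma)\leq CN$.

The particle number $\widehat N$ has mean at most $N-tN^{3/5}$ in $\bar\varrho$. Its variance is $\Theta_{\bar\varrho}(1)+\Tr(\bar\gamma-\bar\gamma^2)$, which is at most $N$ because $\Theta_\Psi(1)\leq0$. Chebyshev's inequality yields
\begin{equation}\label{eq:number}
\ip{\one_{\widehat N>N}}_{\bar\varrho}\leq t^{-2}N^{-1/5},\qquad\mathbb P(\Tr\gamma_\omega>N)\leq t^{-2}N^{-1/5}.
\end{equation}

\emph{Step 3. The error of the Hartree--Fock functional.}
We estimate the negative part $\Theta(\one_B)_-$ in the state $\varrho_\omega$. By \eqref{eq:Theta} and \eqref{eq:tails}, the balls with $r<r_0$ or $r>1/r_0$ contribute at most $Cr_0N$ to $\mathbb E\int\Theta(\one_B)_-\dd\lambda$. From now on let $r_0\leq r\leq1/r_0$. The balls containing a given point then have $\lambda$-measure at most $C/r_0$.

Suppose that $B$ is contained in none of the $Q_b$. Every point of $B$ is then within distance $2/r_0$ of a face, or at distance more than $R$ from all nuclei. Since $\Theta(\one_B)_-\leq n_B$, Lemma~\ref{lem:apriori}(iii) bounds the mean contribution of these balls by
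\[ \frac{CN}{r_0}\Bigl(\frac1{r_0\ell}+\frac1{\sqrt{\log R}}\Bigr). \]

Suppose that $B\subset Q_b$. Let $P_B\leq\one_B$ project onto the basis vectors of $\h_b$ supported in $B$, and put $n_B'=\Tr P_B\gamma_\omega$. The first and last terms in the definition of $\Theta$ do not decrease when $P_B$ is replaced by $\one_B$. Hence $\Theta(\one_B)\geq\Theta(P_B)-(n_B^2-n_B'^2)$. We use this if $n_B\leq A$, and we use \eqref{eq:Theta} otherwise. In both cases
\[ \Theta(\one_B)_-\leq\Theta(P_B)_-+2A(n_B-n_B')+A^{-2/3}n_B^{5/3}. \]

By Poincar\'e's inequality on the cells, $n_B-n_B'$ is at most the mass within distance $2h$ of $\partial B$ plus $h^2$ times the kinetic energy in $B$. The mean integral of the second term is thus at most $CAhN/r_0^2$. That of the third is at most $CA^{-2/3}N/r_0$, by \eqref{eq:tails}. For $\omega\in G$, the bounds of Step~1 and $|\I|\leq\eta m$ show that the first term integrates to at most $C'\eta N$, where $C'$ depends on $t,r_0,\ell,R,h$. Altogether,
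\begin{equation}\label{eq:error}
\mathbb E\Bigl[\one_G\int\Theta(\one_B)_-\dd\lambda\Bigr]
\leq CN\Bigl(r_0+\frac1{r_0^2\ell}+\frac1{r_0\sqrt{\log R}}+\frac1{r_0A^{2/3}}+\frac{Ah}{r_0^2}\Bigr)+C'\eta N.
\end{equation}
Let $\delta>0$ be small, and set $t=\delta$. Choose $r_0$, then $\ell,R,A$, then $h$, and finally $\eta\leq\delta$, so that the right-hand side of \eqref{eq:error} is at most $\delta N$. Take $N$ so large that the bounds in \eqref{eq:number} are at most $\delta$.

\emph{Step 4. Conclusion.}
Let $G'=G\cap\{\Tr\gamma_\omega\leq N\}$. Then $\mathbb P(G')\geq|\ip{\Phi,\Psi}|^2-2\delta$. For $\omega\in G'$, \eqref{eq:Lieb} and \eqref{eq:Theta} give
\[ \En(\varrho_\omega)\geq E_\HF-\frac12\int\Theta(\one_B)_-\dd\lambda. \]
For the other outcomes we use $H\geq E$ on sectors with at most $N$ electrons, and $H\geq-U-CN\geq E-CN$ on sectors with at most $3N$ electrons. Averaging and applying \eqref{eq:number} and \eqref{eq:error}, we find
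\[ \En(\bar\varrho)\geq E+\mathbb P(G')(E_\HF-E)-C\delta N. \]
Since $0\leq E_\HF-E\leq CN$, this and \eqref{eq:average} prove \eqref{eq:main} with $\varepsilon=C\delta$.
\end{proof}

\section{Extensivity of the correlation energy}\label{sec:extensive}

This section proves Theorem~\ref{thm:main}(ii) by contradiction. A determinant with energy $E+o(N)$ must be almost stationary under local double excitations. Its local limits then satisfy an exact identity, which the Coulomb kernel permits only for density matrices of rank at most one.

\subsection{Local stationarity}

\begin{lemma}[Local variations]\label{lem:variation}
Let $\varphi_1,\ldots,\varphi_D\in C_c^\infty(B(0,\Lambda);\C^2)$ be orthonormal, and let $\mathcal Z$ be a set of at most $N$ points with mutual distances greater than $2\Lambda$. For $z\in\mathcal Z$, let $A_z$ be a skew-adjoint, number-conserving polynomial in the operators $a_{z,k}=a(\varphi_k(\cdot-z))$ and their adjoints, with $\|A_z\|\leq1$. Put $A=\sum_zA_z$. If $\Phi$ is a unit vector with $\En(\Phi)\leq E+\delta N$ and $0<\delta\leq1$, then
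\[ |\operatorname{Re}\ip{\Phi,HA\Phi}|\leq C\sqrt\delta\,N, \]
where $C$ also depends on $\Lambda$ and the $\varphi_k$.
\end{lemma}

\begin{proof}
We suppress spin indices. For $|s|\leq1$, write $e^{-sA}a(x)e^{sA}=a(x)+b_s(x)$. Then $b_s$ vanishes outside the balls $B(z,\Lambda)$, and in such a ball
\[ b_s(x)=\sum_k\varphi_k(x-z)\bigl(e^{-sA_z}a_{z,k}e^{sA_z}-a_{z,k}\bigr). \]
This is an odd polynomial in the $a_{z,k}$ and $a_{z,k}^*$. The operators $b_s(x)$, $\nabla b_s(x)$, and $\{a(y),b_s(x)\}$ are uniformly bounded, together with their first two derivatives in $s$.

By \eqref{eq:split}, up to a term independent of $s$,
\[ \En(e^{sA}\Phi)=\|F_1\|^2-\|F_2\|^2+\tfrac12\|F_3\|^2+\tfrac12\|F_4\|^2, \]
where
\begin{align*}
F_1(x)&=\nabla(a+b_s)(x)\Phi,\qquad F_2(x)=(u*\mu)(x)^{1/2}(a+b_s)(x)\Phi,\\
F_3(x,y)&=u(x-y)^{1/2}(a+b_s)(x)(a+b_s)(y)\Phi,\\
F_4(p)&=e^{-sA}\bigl(\dG(g(p-\cdot))-g*\mu(p)\bigr)e^{sA}\Phi.
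\end{align*}
The first three norms are $L^2$ norms, and the last is the Coulomb norm in Lemma~\ref{lem:neutral}. At $s=0$ all four are $O(\sqrt N)$ by Lemma~\ref{lem:apriori}. We claim that the first two derivatives of each $F_i$ in $s$ are also $O(\sqrt N)$.

For $F_1$ and $F_2$, this follows by integrating over the balls. The part of $F_3$ that depends on $s$ is
\[ u(x-y)^{1/2}\bigl(b_s(x)a(y)-b_s(y)a(x)+\{a(x),b_s(y)\}+b_s(x)b_s(y)\bigr)\Phi. \]
The claim follows from $u\in L^1$ and $\int\|a(x)\Phi\|^2\dd x=N$.

The derivative of $F_4$ is the sum over $z$ of the functions
\[ p\longmapsto e^{-sA_z}\bigl[\dG(g(p-\cdot)),A_z\bigr]e^{sA_z}\Phi. \]
Each of them is bounded, because $[\dG(f),a^*(\varphi)]=a^*(f\varphi)$, and is supported in $B(z,\Lambda+1)$. Its integral vanishes, because $A_z$ conserves the particle number. The same holds for the second derivative, and Lemma~\ref{lem:neutral} proves the claim.

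Taylor's formula now gives
\[ E\leq\En(e^{sA}\Phi)\leq E+\delta N+2s\operatorname{Re}\ip{\Phi,HA\Phi}+Cs^2N. \]
Taking $s=\pm\sqrt\delta$ completes the proof.
\end{proof}

Let $w=|x-y|^{-1}$, and write $\gamma_1=\gamma\otimes1$ and $\gamma_2=1\otimes\gamma$. Let $f=f_1\wedge f_2$ and $f'=f_1'\wedge f_2'$ have factors in $C_c^\infty(\R^3;\C^2)$, with the convention $f_1\wedge f_2=2^{-1/2}(f_1\otimes f_2-f_2\otimes f_1)$. Define
\begin{equation}\label{eq:collision}
\mathcal C_\gamma(f,f')=\ip{(1-\gamma_1-\gamma_2)f,\,w\gamma_1\gamma_2f'}-\ip{\gamma_1\gamma_2f,\,w(1-\gamma_1-\gamma_2)f'}.
\end{equation}

Suppose that $\Phi$ is a normalized determinant in $H^1$ with projection $\gamma$. Let $K$ be the normal ordering of $a^*(f_1)a^*(f_2)a(f_2')a(f_1')$ relative to $\Phi$. It is a polynomial in the same four operators, with coefficients bounded independently of $\Phi$. Moreover,
\[ K\Phi=a^*((1-\gamma)f_1)\,a^*((1-\gamma)f_2)\,a(\gamma f_2')\,a(\gamma f_1')\,\Phi, \]
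and $K^*\Phi$ is given by the same formula with $f$ and $f'$ interchanged. Only the pair interaction connects $\Phi$ to a double excitation, so
\[ \ip{\Phi,HK\Phi}=\ip{\gamma_1\gamma_2f',\,w(1-\gamma_1)(1-\gamma_2)f}. \]
For $|\zeta|=1$ it follows that
\[ \operatorname{Re}\ip{\Phi,H(\zeta K-\bar\zeta K^*)\Phi}=\operatorname{Re}\bigl(\bar\zeta\,\mathcal C_\gamma(f,f')\bigr). \]

Let $\mathcal Z$ be any set of nuclei, and let $\gamma^z$ be $\gamma$ translated so that $z$ becomes the origin. Split $\mathcal Z$ into a bounded number of well separated subsets, and apply Lemma~\ref{lem:variation} to each with the best phase at every point. If $\En(\Phi)\leq E+\delta N$ and $\delta\leq1$, we obtain
\begin{equation}\label{eq:stationary}
\sum_{z\in\mathcal Z}|\mathcal C_{\gamma^z}(f,f')|\leq C_{f,f'}\sqrt\delta\,N.
\end{equation}

\subsection{Rigidity}

The limits to be considered need not be projections or have finite trace. The next lemma requires only local bounds.

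\begin{lemma}[Vanishing of all double excitations]\label{lem:rigidity}
Let $0\leq\gamma\leq1$ be an operator on $\h$ such that $\Tr(1-\Delta)\chi\gamma\chi<\infty$ for every real $\chi\in C_c^\infty(\R^3)$. If $\mathcal C_\gamma(f,f')=0$ for all $f,f'$ as above, then $\gamma$ has rank at most one.
\end{lemma}

\begin{proof}
Since $\gamma^2\leq\gamma$, we can write $(\gamma\phi)_\sigma(x)=\ip{k_\sigma(x),\phi}$ with $k_\sigma\in H^1_{\mathrm{loc}}(\R^3;\h)$, where $\sigma$ is the spin index. Fix $f'$, and put $\psi=\gamma f_1'\wedge\gamma f_2'$. By Hardy's inequality, $w(1-\gamma_1-\gamma_2)f'$ lies in $L^2$, and so does $w\psi$ when one variable is restricted to a bounded set. The hypothesis says that
\[ w\psi=(\gamma_1+\gamma_2)w\psi+\gamma_1\gamma_2w(1-\gamma_1-\gamma_2)f'. \]
Thus, for each bounded $\Omega\subset\R^3$, there are $\xi,\xi'\in\h\otimes\h$ with
\begin{equation}\label{eq:range}
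w\psi=\gamma_1\xi+\gamma_2\xi'\qquad\text{on }\Omega\times\Omega.
\end{equation}

\emph{Step 1. The singularity of $w$.}
Integrate one spin component of \eqref{eq:range} against $\chi(x)\beta((y-x)/\epsilon)$, where $\chi\in C_c^\infty(\R^3)$, $\beta\in C_c^\infty(\R^3\setminus\{0\})$, and $\int\beta=0$. The functions
\[ \int\beta(z)k_\sigma(x+\epsilon z)\dd z\qquad\text{and}\qquad\int\beta(z)(\chi k_\sigma)(y-\epsilon z)\dd z \]
are $O(\epsilon)$ in $L^2_{\mathrm{loc}}$. Hence the right-hand side contributes $O(\epsilon^4)$. The left-hand side contributes
\[ \epsilon^2\int\chi(x)\psi(x,x)\dd x\int\frac{\beta(z)}{|z|}\dd z
+\epsilon^3\int\chi(x)(\nabla_y\psi)(x,x)\dd x\cdot\int\frac{z\beta(z)}{|z|}\dd z+o(\epsilon^3). \]
The four moments of $\beta$ appearing here can be prescribed freely. So $\psi$ and $\nabla_y\psi$ vanish almost everywhere on the diagonal. Letting $f_1',f_2'$ run through a countable dense set, we find that, almost everywhere,
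\begin{equation}\label{eq:Wronskian}
k_\sigma\wedge k_\tau=0,\qquad k_\sigma\wedge\partial_ik_\tau=0\qquad\text{for all }\sigma,\tau,i.
\end{equation}

\emph{Step 2. Decomposition into level sets.}
On $\Omega_0=\{k\neq0\}$, the vectors $k_\sigma(x)$ span a complex line $\Lambda(x)\subset\h$. Choose a representative of $k$ that is absolutely continuous on almost every line parallel to a coordinate axis. By \eqref{eq:Wronskian}, $\Lambda$ is locally constant on almost every such line, as long as $k\neq0$. Thus for almost every $x\in\Omega_0$ there is $\delta(x)>0$ such that $\Lambda(x+se_i)=\Lambda(x)$ for $|s|\leq\delta(x)$ and $i=1,2,3$.

Every subset of $\Omega_0$ with positive measure contains a set $G$ of positive measure on which $\delta(x)\geq\delta>0$. Take a cube of side less than $\delta$ in which $G$ has density greater than $9/10$. For independent uniform points $x,x'$ of this cube, the four points
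\[ x,\qquad(x_1',x_2,x_3),\qquad(x_1',x_2',x_3),\qquad x' \]
all lie in $G$ with probability greater than $1/2$. In that case $\Lambda(x)=\Lambda(x')$. By Fubini's theorem, $\Lambda$ is constant on a subset of $G$ with positive measure. Consequently, up to a null set, $\Omega_0$ is a countable union of level sets of $\Lambda$.

\emph{Step 3. The smooth part of $w$.}
Suppose that $\gamma$ has rank at least two. Then at least two level sets have positive measure. We can find disjoint bounded sets $G_1,G_2$ of positive measure, spins $\sigma_1,\sigma_2$, and linearly independent $\phi_1,\phi_2\in\h$ such that $k_{\sigma_j}=\bar\theta_j\phi_j$ on $G_j$, with scalar functions $\theta_j\neq0$.

Choose $f'$ with $\det(\ip{\phi_i,f_j'})\neq0$. On $G_1\times G_2$, the $(\sigma_1,\sigma_2)$ component of $\psi$ is a nonzero multiple of $\theta_1(x)\theta_2(y)$. The two terms on the right of \eqref{eq:range} have the forms $\theta_1(x)p(y)$ and $q(x)\theta_2(y)$. Division by $\theta_1\theta_2$ shows that $|x-y|^{-1}$ is a sum of a function of $x$ and a function of $y$ on $G_1\times G_2$. Hence
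\[ |x-y|^{-1}-|x-y'|^{-1}-|x'-y|^{-1}+|x'-y'|^{-1} \]
vanishes on a set of positive measure in $\R^{12}$. This is impossible, since the function is real analytic and unbounded on the connected set of quadruples of distinct points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
If the assertion fails, there is a sequence of molecules with $N\to\infty$ and normalized determinants $\Phi$ with $\En(\Phi)\leq E+\delta N$, where $\delta\to0$. Let $\rho$ and $\tau$ be the density and the kinetic energy density of $\Phi$.

By Lemma~\ref{lem:apriori}(iii), we can fix $R$ such that, for large $N$, at least half of the mass of $\rho$ lies within distance $R$ of the nuclei, and a maximal $R$-separated set $\mathcal Z$ of nuclei has at most $N/8$ elements. The balls $B(z,2R)$, $z\in\mathcal Z$, cover this neighborhood. Those with mass less than two carry at most $N/4$ in total, so the others carry at least $N/4$. Since $\int\rho^{5/3}\leq CN$, H\"older's inequality shows that there are at least $N/C$ balls of the second kind. Also
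\[ \sum_{z\in\mathcal Z}\int e^{-|x-z|}(\rho+\tau)(x)\dd x\leq CN. \]
Hence at least $N/C$ points $z\in\mathcal Z$ satisfy
\begin{equation}\label{eq:goodsite}
\int_{B(z,2R)}\rho\geq2,\qquad\int e^{-|x-z|}(\rho+\tau)(x)\dd x\leq C.
\end{equation}

By \eqref{eq:stationary} and a diagonal argument, we can select one such point in each molecule so that $\mathcal C_{\gamma^z}(f,f')\to0$ for a countable family of test functions. We take this family to be dense in $H^1$ among the test functions supported in each ball. Along a subsequence, $\gamma^z$ converges in the weak operator topology to some $0\leq\gamma\leq1$. By \eqref{eq:goodsite} and Rellich's theorem, $\chi\gamma^z\chi$ converges in trace norm for every $\chi\in C_c^\infty$, and $\gamma^z\phi\to\gamma\phi$ in $L^2_{\mathrm{loc}}$ for every $\phi\in\h$. Thus $\gamma$ satisfies the local bounds in Lemma~\ref{lem:rigidity}, and $\Tr\gamma\geq2$.

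Every term of \eqref{eq:collision} is a Coulomb integral of two densities, at least one of which contains a test function as a factor. That density converges in $L^2$ and has fixed compact support. Its potential therefore converges uniformly to a function vanishing at infinity. The other density is bounded in $L^1$ and converges in $L^1_{\mathrm{loc}}$. It follows that $\mathcal C_\gamma(f,f')=0$ on the countable family, and by continuity for all test functions. Lemma~\ref{lem:rigidity} gives $\Tr\gamma\leq1$, a contradiction.
\end{proof}

\section{The wall in the presence of a Jastrow factor}\label{sec:jastrow}

This section proves Theorem~\ref{thm:main}(iv). We first show that, in a low-energy state, most atoms are in the helium ground state. We then use configurations in which the two electrons of an atom are farther apart than the range of the Jastrow factor. The ground state is still entangled there, and the determinants alone must produce this entanglement.

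\subsection{One helium atom}

Let $H_{\rm at}$ be the Hamiltonian on $\mathcal F(\h)$ with one nucleus of charge two at the origin. Its two-electron ground state energy $E_{\rm He}$ is a simple isolated eigenvalue. The ground state $\psi$ is a spin singlet times a continuous, strictly positive, rotation invariant function $\psi_0(x,y)$; see \cite[Theorems~C.1.1 and C.1.3]{Simon1982} for continuity and positivity. Away from collisions, $\psi_0$ is real analytic. Let $P$ be the projection onto $\psi$ in Fock space.

\begin{lemma}[Neutrality and entanglement]\label{lem:helium}\leavevmode
\begin{enumerate}
\item Put $e_*=E_{\rm He}+0.84$. There is $\alpha>0$ such that $H_{\rm at}+0.42\,\widehat N\geq e_*+\alpha(1-P)$.
\item If $A,A'\subset\R^3\setminus\{0\}$ are balls with disjoint closures, then the kernel $\psi_0$ has infinite rank on $A\times A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
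The two lowest levels of $-\Delta-2/|x|$ are $-1$ and $-1/4$, and the lowest orbital is $\varphi=\pi^{-1/2}e^{-|x|}$. The trial function $e^{-27(|x|+|y|)/32}$ gives $E_{\rm He}\leq-2(27/32)^2$, so $e_*<-0.583$. On the sectors with zero and one electron, the operator in (i) is at least $-0.58$.

In the state $\varphi\otimes\varphi$, the mean of $|x-y|^2$ is $6$. The Cauchy--Schwarz inequality therefore gives $|x-y|^{-1}\geq6^{-1/2}|\varphi\otimes\varphi\rangle\langle\varphi\otimes\varphi|$. Let $n_\uparrow,n_\downarrow$ be the occupation numbers of $\varphi$. On the sector with $k\geq3$ electrons,
\[ H_{\rm at}+0.42k\geq-\tfrac34(n_\uparrow+n_\downarrow)+6^{-1/2}n_\uparrow n_\downarrow+0.17k\geq-\tfrac32+6^{-1/2}+0.51>-0.582. \]
The gap in the two-electron sector now proves (i).

Suppose that $\psi_0$ has finite rank on $A\times A'$. By the Schr\"odinger equation, so does $\psi_0(x,y)/|x-y|$. There is then a nontrivial relation $\sum_ic_i\psi_0(x,y_i)/|x-y_i|=0$ on $A$, with distinct $y_i\in A'$. By analyticity it holds for all $x\notin\{0,y_1,y_2,\ldots\}$. Letting $x\to y_i$ gives $c_i\psi_0(y_i,y_i)=0$ for each $i$, which contradicts positivity.
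\end{proof}

\subsection{Many helium atoms}

Given $r$, fix balls $A,A'$ as in Lemma~\ref{lem:helium} at distance greater than $r$. The component of $\psi$ with one electron in each ball has a Schmidt decomposition
\[ \sum_{j\geq1}s_j\,\alpha_j\otimes\beta_j\in L^2(A;\C^2)\otimes L^2(A';\C^2),\qquad s_1\geq s_2\geq\cdots>0. \]
The number $s_5$ depends only on $r$. Fix $\eta>0$ so small that, for some $c_1>0$ and all $L$,
\begin{equation}\label{eq:eta}
\binom L{\lfloor\eta L\rfloor}(1-s_5^2)^{(1-\eta)L}\leq e^{-c_1L}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
\emph{Step 1. Most atoms are in the ground state.}
Put $a=d_r/10$, which will be large. In this step $C$ is an absolute constant. Let $v_a=a^{-1}v(\cdot/a)$ and $u_a=|\cdot|^{-1}-v_a$. Then $u_a\geq0$ is supported in $|x|\leq a$, and $u_a\geq|\cdot|^{-1}-C/a$. Let $U_{\rm n}$ be the nuclear repulsion. Since $v_a$ is positive definite, the computation leading to \eqref{eq:split} gives
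\[ H+U_{\rm n}\geq\sum_i\bigl(-\Delta_{x_i}-u_a*\mu(x_i)\bigr)+\sum_{i<j}u_a(x_i-x_j)-CL/a. \]

Choose a smooth partition $\sum_{\nu=0}^L\chi_\nu^2=1$ with $\sum_\nu|\nabla\chi_\nu|^2\leq C/a^2$. For $\nu\geq1$ we require $\chi_\nu=1$ on $B(R_\nu,2a)$ and $\chi_\nu=0$ outside $B(R_\nu,4a)$. The isometry $\mathcal Lf=(\chi_\nu f)_{\nu=0}^L$ maps $\h$ into $\h^{L+1}$, whose Fock space has one factor for each label $\nu$. Apply the IMS localization formula, and discard the kinetic energy with label $0$ and the repulsion between different labels or within label $0$. This gives
\[ H+U_{\rm n}\geq\Gamma(\mathcal L)^*\Bigl(\sum_{\nu=1}^LH_\nu\Bigr)\Gamma(\mathcal L)-CL/a, \]
where $H_\nu$ is $H_{\rm at}$, centered at $R_\nu$, with the repulsion replaced by $u_a$.

On sectors with $k\leq8$ electrons, this replacement lowers the energy by at most $C/a$. For $k\geq9$, dropping the repulsion gives $H_\nu+0.42k\geq-\frac32+0.17k>0$. We may assume $\alpha\leq1/2$. Lemma~\ref{lem:helium}(i) thus holds for $H_\nu$ up to $C/a$, with the translated projection $P_\nu$. There are $2L$ electrons in total, so
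\[ \En(\Psi)+U_{\rm n}\geq LE_{\rm He}+\alpha\sum_{\nu=1}^L\ip{1-P_\nu}_{\Gamma(\mathcal L)\Psi}-CL/a. \]

For an upper bound on $E$, take the exterior product of radially cut-off helium ground states with disjoint supports. The atoms are neutral and their densities are radial, so they do not interact, by Newton's theorem. Hence $E+U_{\rm n}\leq L(E_{\rm He}+o(1))$ as $a\to\infty$, uniformly in $L$.

If $d_r$ is large and $c$ is small, then $\En(\Psi)\leq E+cN$ implies $\sum_\nu\ip{1-P_\nu}\leq\eta L/4$. Let $\Pi$ be the spectral projection onto $\sum_\nu(1-P_\nu)\leq\eta L$. Markov's inequality gives
\begin{equation}\label{eq:Pi}
\|\Pi\,\Gamma(\mathcal L)\Psi\|^2\geq\tfrac34.
\end{equation}
We also take $d_r$ so large that $A\cup A'\subset B(0,2a)$ and $a>r$.

\emph{Step 2. The overlap of a short expansion with many ground states.}
Let $\Phi\in\Sl_n$ and $\Xi=\Gamma(\mathcal L)e^F\Phi$. We claim that, for every $S\subset\{1,\ldots,L\}$,
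\begin{equation}\label{eq:overlap}
\Bigl\|\prod_{\nu\in S}P_\nu\,\Xi\Bigr\|^2\leq n(1-s_5^2)^{|S|}\|\Xi\|^2.
\end{equation}
We may restrict $\Xi$ to the sector in which each label in $S$ carries two electrons.

Describe the two electrons of an atom in $S$ by the following coordinates. If one lies in $R_\nu+A$ and the other in $R_\nu+A'$, use the index pair $(i,j)$ of the expansion in $\alpha_i\otimes\beta_j$, with both systems completed to orthonormal bases. Otherwise use positions and spins. In these coordinates let $\theta$ be the function equal to $s_5^2/s_i^2$ at $(i,j)$ for $i,j\leq5$, and zero elsewhere. Then $0\leq\theta\leq1$, the vector $\theta^{1/2}\psi$ is $s_5$ times the $5\times5$ identity matrix, and $\|(1-\theta)^{1/2}\psi\|^2=1-5s_5^2$. For $K\subset S$ put
\[ \Xi_K=\prod_{\nu\in K}\theta_\nu^{1/2}\prod_{\nu\in S\setminus K}(1-\theta_\nu)^{1/2}\,\Xi,\qquad\text{so that}\quad\sum_{K\subset S}\|\Xi_K\|^2\leq\|\Xi\|^2. \]

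Fix all coordinates except those of the atoms in $K$. Then $\Xi_K$ becomes a matrix with rows $(i_\nu)_{\nu\in K}$ and columns $(j_\nu)_{\nu\in K}$. We show that its rank is at most $n4^{|K|}$.

The electrons that are not fixed in position lie in distinct balls $R_\nu+A$ or $R_\nu+A'$, and so they are pairwise more than $r$ apart. On them $e^F$ is a product of bounded one-electron functions. Fixing an electron, or integrating it against an orbital, turns a determinant into a multiple of a determinant with one electron fewer. We are left with $n$ determinants in $2|K|$ electrons. By Laplace expansion, each has rank at most $\binom{2|K|}{|K|}\leq4^{|K|}$ between the two groups of electrons. The factors $\theta_\nu^{1/2}$ only rescale rows and delete columns. This proves the rank bound.

The trace norm of a matrix is at most the square root of its rank times its Hilbert--Schmidt norm. The matrix $(\theta^{1/2}\psi)^{\otimes K}$ has operator norm $s_5^{|K|}$. Inserting $1=\theta+(1-\theta)$ at each atom of $S$, we obtain
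\[ \Bigl\|\prod_{\nu\in S}P_\nu\,\Xi\Bigr\|\leq\sum_{K\subset S}\bigl(n\,(4s_5^2)^{|K|}(1-5s_5^2)^{|S\setminus K|}\bigr)^{1/2}\|\Xi_K\|. \]
The Cauchy--Schwarz inequality and the binomial theorem give \eqref{eq:overlap}.

\emph{Step 3. Conclusion.}
The projection $\Pi$ is bounded by the sum of $\prod_{\nu\in S}P_\nu$ over all $S$ with $|S|=L-\lfloor\eta L\rfloor$. By \eqref{eq:eta} and \eqref{eq:overlap},
\[ \|\Pi\,\Xi\|^2\leq ne^{-c_1L}\|\Xi\|^2. \]
If $\|\Psi-e^F\Phi\|<1/2$, then $\|\Xi\|\leq3/2$, and \eqref{eq:Pi} gives $\|\Pi\,\Xi\|>1/3$. Hence $n\geq e^{c_1L}/21$. For $c<c_1/2$ and large $N=2L$, this contradicts $n\leq e^{cN}$.
\end{proof}

\section{Concluding remarks}

For every large molecule, a subexponential number of determinants recovers a vanishing fraction of the correlation energy and has vanishing overlap with the ground state. The convergence exponents obtained from mixed and Barron regularity are thus independent of $N$, but the number of terms needed for a fixed accuracy is exponential. For systems of helium atoms, this remains true after the Coulomb singularities have been removed by a Jastrow factor of finite range.

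The results have three limitations. First, the constants are not explicit, and $c_0$ is obtained by compactness. Second, for general molecules we prove that the overlap tends to zero, but not that it decays exponentially. Third, Theorem~\ref{thm:main}(iv) is restricted to helium atoms at a large, although fixed, separation. We expect it to hold for all molecules, but we have not proved this.

The lower bounds do not apply to coupled cluster wave functions, tensor networks, backflow determinants, or general deep networks, which can encode exponentially many determinants with few parameters. Some restriction on the multiplicative factor is also unavoidable; compare the completeness result of Carleo and Rossi \cite{CarleoRossi2026}. What the theorem shows is that an ansatz of polynomial size can improve the Hartree--Fock energy per electron of a large molecule only by leaving the class of short determinant expansions.

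\end{document}
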